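\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathscr C}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title{Mean-Field Behavior for Percolation of Hard Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the hard-sphere gas in $\R^d$ with core diameter $\sigma<1$, and join two spheres when their centers are at distance at most one. We prove the triangle condition and show that the exponents $\gamma$, $\beta$ and $\delta$ take their mean-field values $1$, $1$ and $2$, provided that $d$ is large and $\sigma^d$ is below an absolute constant. In high dimensions this covers every fixed ratio of core diameter to connection range. The gas satisfies neither the FKG nor the BK inequality. We establish a BK inequality, with a factor two, for sets that interact weakly, and we show by induction on scales that critical paths rarely come close to themselves.
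\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Hard spheres with penetrable shells}

Normalize Lebesgue measure on $\R^d$ so that the closed unit ball $B$ has volume one. Fix $\sigma\in(0,1)$. The open ball $B_\sigma$ of radius $\sigma$ has volume
\[ \eps:=\sigma^d. \]
A set is \emph{hard-core} if its points are at mutual distance at least $\sigma$. For bounded $D\subset\R^d$, let $\mu_D$ be the law of a Poisson process of intensity $z$ on $D$, conditioned to be hard-core. The parameter $z$ is the \emph{activity}. Throughout, $0<z\le2$ and $\eps$ is small. Then $\mu_D$ is defined for unbounded $D$ as a local limit (see Section~\ref{sec:construction}). The \emph{hard-sphere gas} $\mu:=\mu_{\R^d}$ is invariant under isometries, and we write $\rho$ for its intensity.

Two points of a configuration $\eta$ are \emph{adjacent} if their distance is at most one. In other words, each particle has an impenetrable core of diameter $\sigma$ and a penetrable shell of outer diameter $1$, and particles are joined when their shells overlap. This is known as the penetrable-concentric-shell or cherry-pit model.

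The Palm measure $\p^0$ is the law of $\eta\cup\{0\}$, where $\eta$ has law $\mu_{\R^d\setminus B_\sigma}=\mu(\,\cdot\mid\eta\cap B_\sigma=\varnothing)$. Let $\C$ be the cluster of the origin, and set
\[ \chi(z):=\E^0|\C|,\qquad\theta(z):=\p^0(|\C|=\infty),\qquad z_c:=\inf\{z\in(0,2]:\theta(z)>0\}. \]
The \emph{pair-connectedness function} $\tau_z$ is the density of the measure $A\mapsto\E^0|(\C\setminus\{0\})\cap A|$.

\subsection{Main results}

\begin{theorem}[Triangle condition]\label{thm:triangle}
There are absolute constants $d_0,C<\infty$ and $\eps_0>0$ such that, if $d\ge d_0$ and $\sigma^d\le\eps_0$, then $1\le z_c\le11/6$ and
\[ \iint\tau_{z_c}(x)\,\tau_{z_c}(y)\,\tau_{z_c}(x+y)\dd x\dd y\le C. \]
\end{theorem}

\begin{theorem}[Critical exponents]\label{thm:exponents}
There are absolute constants $0<c<C<\infty$ such that, under the same assumptions,
\begin{align}
c\,(z_c-z)^{-1}&\le\chi(z)\le C\,(z_c-z)^{-1}&&(0<z<z_c),\label{eq:gamma}\\
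c\,n^{-1/2}&\le\p^0_{z_c}(|\C|\ge n)\le C\,n^{-1/2}&&(n\ge1),\label{eq:delta}\\
c\,(z-z_c)&\le\theta(z)\le C\,(z-z_c)&&(z_c\le z\le2).\label{eq:beta}
\end{align}
In particular, the transition is sharp and $\theta(z_c)=0$.
\end{theorem}

The assumption on $\sigma$ holds as soon as $\sigma\le1-\log(1/\eps_0)/d$. Thus the theorems apply to every fixed $\sigma<1$ in all large dimensions, and to shells whose thickness is of order $1/d$. We make no attempt to estimate $d_0$, although $d>6$ should suffice. Thinner shells are not covered.

\subsection{Earlier work and discussion}

Percolation of hard spheres with shells is a standard model of connectivity in suspensions and composites \cite{BSGW,Tor}. It is expected that the hard core moves the threshold but does not change the exponents, and this has been tested numerically in low dimensions \cite{LT}. Rigorous work has mainly concerned the existence of a percolating phase; see Aristoff \cite{Ari}, Stucki \cite{Stu} and Jansen \cite{Jan}.

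Aizenman and Newman \cite{AN} introduced the triangle condition for Bernoulli percolation, and Hara and Slade \cite{HS} verified it in high dimensions by the lace expansion. The closest predecessor of our theorems is the Poisson case $\sigma=0$. There, Heydenreich, van der Hofstad, Last and Matzke \cite{HHLM} proved the triangle condition and $\gamma=1$, and Caicedo and Dickson \cite{CD} derived further exponents. Duminil-Copin, Markar, Panis and Slade \cite{DMPS} and Blanc-Renaudie \cite{BR} have recently given approaches to mean-field percolation that avoid the lace expansion. All these percolation results use independence, through the BK inequality or through the fact that conditioning on a cluster can only make other connections less likely. To our knowledge, the exponents have not been determined for the hard-sphere gas with any $\sigma>0$.

The obstacle is that repulsion creates attraction. Two spheres at a distance between $\sigma$ and $2\sigma$ are positively correlated, because the regions that they exclude overlap. Similarly, the empty region around a cluster raises the density next to it. The effect is small, but a loss of a factor $1+\eps$ per contact would destroy any estimate on long paths with many contacts. We therefore have to prove that such paths are rare at all scales.

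Several ingredients are borrowed. Swapping components of two replicas goes back to disagreement percolation \cite{BM}, and van den Berg and Gandolfi \cite{BG} combined it with Reimer's inequality \cite{Rei} for lattice Gibbs measures. Our graphical construction is a variant of the loss networks in \cite{FFG}. The use of a ghost field in the OSSS inequality is due to Hutchcroft \cite{Hut20}, the inequality \eqref{eq:Mder} is in the spirit of \cite{New,Hut22}, and the averaging in Section~\ref{sec:main} follows \cite{DRT}. Bounding intrinsic balls by the susceptibility is an idea of Sapozhnikov \cite{Sap}. Comparing $\chi'$ with $\chi^2$ by cutting at a pivotal point comes from \cite{AN}, and in the continuum from \cite{HHLM}. Inductions on scales that control the self-interaction of a high-dimensional path appear, in a different setting, in \cite{ES}.

\subsection{Overview of the proof and notation}

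Section~\ref{sec:prelim} provides a Margulis--Russo formula, differential inequalities, and a BK inequality for weakly interacting sets. The differential inequalities reduce Theorem~\ref{thm:exponents} to the upper bound in \eqref{eq:gamma}.

Section~\ref{sec:rings} is the core of the paper. Assuming a bound on $\chi$, we prove two estimates together: \emph{rings}, which are cycles with at most two short jumps, are rare, and long paths spread out. If rings are rare, a path can be cut into weakly interacting halves. These can be rotated independently, so the path spreads out. Conversely, a large ring either has a spread-out arc that can be rotated freely, or it contains many small rings or crumpled paths that interact weakly. Both alternatives are very unlikely.

In Section~\ref{sec:bootstrap} we deduce that $\chi'\ge\frac34\chi^2$, which improves the assumed bound on $\chi$. Section~\ref{sec:main} completes the proofs.

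\paragraph{Notation.} We write $t=\log z$. Paths are self-avoiding, and their length is their number of edges. For a path $\gamma$, the subpath between indices $i$ and $j$ is $\gamma[i,j]$. The \emph{intensity} of a stationary random set of tuples of points is the expected number of tuples with first entry in $B$. By mass transport, any other entry could be used. The symbol $|\cdot|$ denotes norm, volume or cardinality. The constants $c,C$ are absolute, and $\eps_0$ is decreased finitely many times without comment.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic identities}

The Georgii--Nguyen--Zessin formula states that, if $\eta$ has law $\mu_D$ and $g\ge0$, then
\begin{equation}\label{eq:GNZ}
\E\sum_{\substack{x_1,\dots,x_j\in\eta\\\text{distinct}}}g(\vec x,\eta\setminus\vec x)=z^j\int_{D^j}\E\big[g(\vec x,\eta)\one\{\eta\cup\vec x\text{ is hard-core}\}\big]\dd\vec x.
\end{equation}
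We usually drop the indicator to get an upper bound. For example, counting paths gives $\chi(z)\le1/(1-z)$ for $z<1$.

For bounded $U$, let $V(U):=-\log\mu(\eta\cap U=\varnothing)$. For $z\eps<1/e$, the Mayer expansion \cite{Rue} reads
\[ V(U)=\sum_{n\ge1}\frac{z^n}{n!}\int u_n(\vec x)\one\{\vec x\cap U\ne\varnothing\}\dd\vec x. \]
By Penrose's bound \cite{Pen}, $|u_n(\vec x)|$ is at most the number of spanning trees of the graph that joins entries of $\vec x$ at distance less than $\sigma$. Summing over the $n^{n-2}$ trees gives
\begin{align}
|\partial_t^jV(U)|&\le3|U|\qquad(j=0,1,2),\label{eq:V1}\\
V(U_1\cup U_2)&\le V(U_1)+V(U_2)+\iint\one_{U_1}(x)\one_{U_2}(x+y)\dd x\,\pi(\mathrm dy),\label{eq:V2}
\end{align}
where $\pi$ is a rotation-invariant measure of mass at most $3$. For \eqref{eq:V2}, note that $V(U_1)+V(U_2)-V(U_1\cup U_2)$ consists of the terms in which $\vec x$ meets both sets.

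By \eqref{eq:GNZ}, $\rho=ze^{-V(B_\sigma)}\in[ze^{-3\eps},z]$. Moreover, on finite connected hard-core sets $S\ni0$, the cluster $\C$ has density
\begin{equation}\label{eq:density}
w(S)=z^{|S|-1}\exp\big(V(B_\sigma)-V(S+B)\big).
\end{equation}

We also need two facts about independent uniform rotations $\Theta_i$. For any vectors $x_i$, not all zero, the ratio $|\sum_i\Theta_ix_i|^2/\sum_i|x_i|^2$ has mean one and variance at most $2/d$. In particular, a sum of $n$ independent uniform points of $B$ has squared norm tending to $n$ in probability as $d\to\infty$. Secondly, for $\beta>0$, $\kappa\ge0$, $j\le5$ and $d\ge d(\beta)$,
\begin{equation}\label{eq:rot}
\E\Big(\kappa+\Big|\sum_{i\le j}\Theta_ix_i\Big|^2\Big)^{-\beta}\le16\Big(\kappa+\sum_{i\le j}|x_i|^2\Big)^{-\beta}.
\end{equation}
Indeed, $\kappa+|x+\Theta y|^2\ge(\kappa+|x|^2+|y|^2)(1-|\zeta|)$, where $\zeta$ is a coordinate of a uniform unit vector. We have $\E(1-|\zeta|)^{-\beta}\le2$ for large $d$, and \eqref{eq:rot} follows by iteration.

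\subsection{A graphical construction}\label{sec:construction}

Let $\Pi$ be a Poisson process of intensity $z$ on $D\times\R$. Call $(x',s')$ a \emph{parent} of $(x,s)$, and the latter a \emph{child} of the former, if $|x-x'|<\sigma$ and $s-1<s'<s$. The expected number of chains of $n$ successive parents from a given point is at most $(z\eps)^n$, so every point has finitely many ancestors. We may therefore declare a point \emph{accepted} exactly when none of its parents is accepted. The \emph{state} at time $s$ is the set of accepted points with times in $(s-1,s]$. Let $\eta(\Pi)$ be the set of locations in the state at time $0$.

The state has law $\mu_D$ with independent uniform time marks. To see this for bounded $D$, read the marks modulo one. Up to an event of probability $O(\delta^2)$, running the dynamics for time $\delta$ resamples the points with marks in an interval of length $\delta$ from their conditional law. Hence the marked measure is invariant. The dynamics forgets its initial state once no point arrives for a unit of time, so the claim follows. As sets of ancestors are finite, $\mu_D$ converges in total variation on bounded sets when $D$ increases. This proves the claim for all $D$.

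\subsection{Margulis--Russo formula and differential inequalities}

In this subsection $D=\R^d\setminus B_\sigma$, so that $\eta\cup\{0\}$ has law $\p^0$. A function is \emph{local} if it is bounded and depends only on the points in a bounded set. For increasing $f$, put
\[ \I(f):=\E\sum_{y\in\eta}\big(f(\eta)-f(\eta\setminus\{y\})\big),\qquad\tilde f(\Pi):=f(\eta(\Pi)). \]

\begin{lemma}[Margulis--Russo formula]\label{lem:russo}
If $f$ is local and increasing, then
\[ J:=z\int\E\big|\tilde f(\Pi\cup\{u\})-\tilde f(\Pi)\big|\dd u\le2\I(f),\qquad\big|\partial_t\E f-\I(f)\big|\le4\eps\,\I(f). \]
In particular, $\chi$ and $\theta$ are non-decreasing in $z$.
\end{lemma}

\begin{proof}
Adding $u$ can change $\tilde f$ only if a chain of children leads from $u$ to a fixed bounded set. These chains have finite total weight, so $J<\infty$. The same bound lets us pass from bounded regions to $D\times\R$ in the perturbation formula for Poisson processes \cite[Chapter 19]{LP}, which gives
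\[ \partial_t\E f=z\int\E\big[\tilde f(\Pi\cup\{u\})-\tilde f(\Pi)\big]\dd u. \]

If $u=(y,s)$ is rejected, it has no effect. Otherwise, for $0\le r\le1$, let $f_r$ be the value of $\tilde f$ when $u$ blocks only its children with times before $s+r$, and $u$ is itself omitted from $\eta$. Then $f_0=\tilde f(\Pi)$. The difference $\tilde f(\Pi\cup\{u\})-f_1$ is non-negative, and by the Mecke formula it contributes exactly $\I(f)$ to the integral.

The function $r\mapsto f_r$ jumps only when $s+r$ is the time of a child $u'\in\Pi$ of $u$. Let $\xi$ be the state just before that time, for the process $\Pi\cup\{u\}$. Up to sign, the jump is the effect of offering $u'$ to the state $\xi\setminus\{u\}$. Let $g_{u'}(\xi)$ be the conditional expectation of $|\tilde f(\Pi\cup\{u'\})-\tilde f(\Pi)|$, given that the state before $u'$ is $\xi$. By the Mecke formula, and by \eqref{eq:GNZ} for the marked state, the jumps contribute at most
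\[ z\int\E\sum_{u\in\xi\text{ parent of }u'}g_{u'}(\xi\setminus\{u\})\dd u'\le z\int z\eps\,\E g_{u'}(\xi)\dd u'=z\eps J \]
in absolute value. Thus $J\le\I(f)+z\eps J$ and $|\partial_t\E f-\I(f)|\le z\eps J$.
\end{proof}

Define the \emph{magnetization} $M=M(t,h):=\E^0[1-e^{-h|\C|}]$.

\begin{lemma}[A covariance bound]\label{lem:osss}
If $f$ is local and increasing, then $\operatorname{Cov}(f,1-e^{-h|\C|})\le CM\,\partial_t\E f$.
\end{lemma}

\begin{proof}
We use the two-function OSSS inequality \cite{OSSS}. It states that if an algorithm queries independent coordinates and computes $g\in\{0,1\}$ in finitely many steps, then $\operatorname{Cov}(\tilde f,g)\le\sum_Q\delta_Q\operatorname{Inf}_Q$. Here $\delta_Q$ is the probability that coordinate $Q$ is queried, and $\operatorname{Inf}_Q$ is the expected absolute change of $\tilde f$ when $Q$ is resampled.

Partition $\R^d$ into very small cubes, of diameter less than $\sigma$, and color each green independently with probability $1-e^{-h}$. Partition space-time into \emph{cells}, each the product of a cube and a very short interval. The coordinates are the restrictions of $\Pi$ to the cells. Removing the points of a cell one at a time, in random order, gives
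\[ \sum_Q\operatorname{Inf}_Q\le2e^{z|Q|}J\le C\,\partial_t\E f. \]

For a bounded set $\Lambda\ni0$, let $g$ indicate that the cluster of the origin inside $\Lambda$ meets a green cube. A cube contains at most one point, so $\E[g\mid\eta]\uparrow1-e^{-h|\C|}$ as $\Lambda\uparrow\R^d$. Given the colors, we compute $g$ by finding $\eta$ in the green cubes that meet $\Lambda$, then in $x+B$ for every $x\in\Lambda$ found so far, and so on. To find $\eta$ in a set $U$, we query the cells needed to reveal the points of $\Pi$ in $U\times(-1,0]$ and all their ancestors. It remains to show that $\delta_Q\le CM$, on average over the colors.

Let $W(\Pi)$ be the union of the green cubes and of the balls $x+B$, where $x\in\eta$ is connected in $\eta$ to a point in a green cube. Since $\mu_D\le2\mu$ and $1-e^{-h}\le M$, a given cube meets $W(\Pi)$ with probability at most $CM$.

Let $Q^+$ be the set of possible children of points of $Q$. For small cells, $|Q^+|\le2\eps$. Let $\Delta$ consist of $\Pi\cap Q^+$ and all its descendants. If $Q$ is queried, then its cube meets $W(\Pi)$, or some point of $\Delta$ is located in $W(\Pi)$. Deleting $\Delta$ does not change the status of any other point. In the second case, follow a path from a green cube until it first uses a point of $\Delta$; this shows that some point of $\Delta$ is located in $W(\Pi\setminus\Delta)$. By the Mecke formula and Cayley's formula, this event has probability at most
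\[ CM\sum_{n\ge1}\frac{n\,(n+1)^{n-1}(2z\eps)^n}{n!}\le CM.\qedhere \]
\end{proof}

\begin{prop}[Differential inequalities]\label{prop:diff}
For $h>0$ and $n\ge1$,
\begin{gather}
0\le\partial_tM\le3M/\sqrt h,\label{eq:Mder}\\
2M(t,h)-M(t,2h)\le M^2+CM\,\partial_tM,\label{eq:AB}\\
\partial_t\log\p^0(|\C|\ge n)\ge cn/\chi-C.\label{eq:tail}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{eq:V1} and \eqref{eq:density}, $|\partial_t\log w(S)|\le5|S|$ and $|\partial_t^2\log w(S)|\le4|S|$. Hence we may differentiate $1-M=\E^0e^{-h|\C|}$ twice under the integral, and
\[ \partial_t^2M=-\E^0\Big[e^{-h|\C|}\big((\partial_t\log w)^2+\partial_t^2\log w\big)\Big]\le4\E^0\big[|\C|e^{-h|\C|}\big]\le4M/h, \]
where the expectations are over finite clusters. As $M$ is non-decreasing in $t$, Taylor's formula gives $0\le M(t-\sqrt h,h)\le3M-\sqrt h\,\partial_tM$. This is \eqref{eq:Mder}.

For \eqref{eq:AB}, apply Lemma~\ref{lem:osss} to $1-e^{-h(|\C|\wedge n)}$ and let $n\to\infty$. The derivatives converge because $|\partial_t\p^0(|\C|=j)|\le5j$. For \eqref{eq:tail}, apply it to $\one\{|\C|\ge n\}$ with $h=1/n$. The covariance is at least $(1-e^{-1}-M)\,\p^0(|\C|\ge n)$, and $M\le\chi/n$.
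\end{proof}

\subsection{A BK inequality}

Let $b:=\one_{B_\sigma}$, and define
\[ k:=\sum_{j\ge1}2^{2j-1}b^{\star2j},\qquad k(S,S'):=\sum_{x\in S,\,y\in S'}k(x-y),\qquad T_N:=B\cup\{k\ge N^{-3}\}\quad(N\ge1). \]
The function $k$ is radially non-increasing, $k\le3\eps$, $\int k\le1$, and $k(x)\le2(2\eps)^{|x|-1}$. Therefore
\begin{equation}\label{eq:T}
T_N\text{ is a centered ball of volume at most }N^3\text{ and radius at most }2+\log N.
\end{equation}

\begin{definition}
Disjoint finite sets $S_1,\dots,S_r$ are \emph{decoupled} if, for some finite set $E$,
\[ 2\eps|E|+\sum_{i<j}k(S_i\setminus E,S_j\setminus E)\le\tfrac12. \]
A \emph{marked family} $\A$ is a measurable collection of pairs $(S,\vec x)$, where $S$ is a finite set and $\vec x$ is a tuple of its points, of fixed length. We call $S$ a \emph{witness} for $\vec x$. Let $m_\A$ be the intensity measure, under $\mu$, of the set of tuples that have a witness contained in $\eta$.
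\end{definition}

\begin{theorem}[BK inequality]\label{thm:BK}
Let $\A_1,\dots,\A_r$ be marked families. The tuples $(\vec x_1,\dots,\vec x_r)$ that have decoupled witnesses $S_1,\dots,S_r\subset\eta$ have intensity measure at most $2^{r-1}m_{\A_1}\otimes\dots\otimes m_{\A_r}$.
\end{theorem}

\begin{proof}
By induction, it suffices to treat $r=2$. By monotone and local convergence, we may assume that all witnesses lie in a bounded set and that $\eta$ has law $\mu_D$ with $D$ bounded. Fix a measurable set $Y$ of pairs of tuples. Let $Z$ be the expected number of pairs in $Y$ with decoupled witnesses in $\eta$.

Let $\eta'$ be an independent copy of $\eta$. Join points of $\eta\cup\eta'$ at distance less than $\sigma$, and call the components \emph{blocks}. Given $\eta\cup\eta'$, its partition into $\eta$ and $\eta'$ is a uniform proper two-coloring. It is thus encoded by one fair bit per block, and flipping all bits exchanges $\eta$ and $\eta'$. Reimer's inequality \cite{Rei} (see also \cite[Section 1.1]{BG}) states that
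\[ |A_1\,\square\,A_2|\le|A_1\cap\bar A_2|\qquad(A_1,A_2\subset\{0,1\}^n), \]
where $\square$ is disjoint occurrence and the bar flips all bits. Apply it, for each pair of tuples in $\eta\cup\eta'$, to the events that $\vec x_i$ has a witness in $\eta$. We find that the expected number of pairs in $Y$ with witnesses in $\eta$ that meet no common block is at most $(m_{\A_1}\otimes m_{\A_2})(Y)$. We show that this number is at least $Z/2$.

For each pair counted by $Z$, select the first decoupled witnesses $(S_1,S_2)$ in some fixed measurable order, together with a set $E=E(S_1,S_2)$. If they meet a common block, take a shortest chain between them in this block. Either a point of $E$ is within distance $\sigma$ of $\eta'$, or the chain joins $S_1\setminus E$ to $S_2\setminus E$. The interior points of the chain alternate between $\eta'$ and $\eta\setminus(S_1\cup S_2)$.

The selected pair is still the first one after the interior points are removed from $\eta$. Hence we can integrate out these points by \eqref{eq:GNZ}. A chain from $x$ to $y$ with $2j-1$ interior points gives a factor of at most $2^{2j-1}b^{\star2j}(x-y)$. The selected pairs that meet a common block therefore have expected number at most
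\[ \E\sum_{\text{selected pairs}}\big(2\eps|E|+k(S_1\setminus E,S_2\setminus E)\big)\le Z/2.\qedhere \]
\end{proof}

We often use the following consequence for translation-invariant families. Suppose that the $r$ sets are arranged in a tree, and that along each edge of this tree two specified marks differ by an element of $T_N$. Integrating from the leaves shows that such tuples have intensity at most $(2N^3)^{r-1}$ times the product of the individual intensities.

\section{Bounds on rings and paths}\label{sec:rings}

Throughout this section, we fix $z\in[1/2,2]$ and assume the bootstrap hypothesis
\begin{equation}\label{eq:B}
\chi(ze^{-s})\le4/s\qquad(0<s\le1).\tag{B}
\end{equation}
We set $\Gamma:=400$ and $K:=72\Gamma$. We then choose $a$, $n_0$, $n_1$, and finally $d_0$ and $1/\eps_0$, each large in terms of the preceding ones. The constants $C$ in this section do not depend on these choices.

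\subsection{Moment bounds}

Let $H_N$ be the graph on $\eta$ that joins $x$ and $y$ if their graph distance is at most $N$ or if $x-y\in T_N$. A translation-invariant class of finite sets is \emph{$p$-rare} if some stationary subset of $\eta$ of intensity at most $p$ meets every member of the class contained in $\eta$.

\begin{lemma}[Counting marks]\label{lem:count}
\textup{(a)} For $n\ge1$, the pairs at graph distance at most $n$ have intensity at most $60n$.

\textup{(b)} Let $N\ge2$, and consider a $p$-rare class whose members have $H_N$-diameter at most $5$. The $j$-tuples of points that lie in a common member have intensity at most $N^Cp^{1/2}$, where $C$ depends only on $j$.
\end{lemma}

\begin{proof}
Let $\C_n$ be the graph ball of radius $n$ around the origin. A $j$-tuple of points in $\C_n$ depends on at most $jn$ pivotal points, so $\I(|\C_n|^j)\le jn\,\E^0|\C_n|^j$. By Lemma~\ref{lem:russo},
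\[ \E^0_t|\C_n|^j\le e^{2j}\,\E^0_{t-1/n}|\C|^j. \]
For $j=1$, this gives (a). Integrating \eqref{eq:tail} from $t-s$ to $t-s/2$ and using \eqref{eq:B} gives $\p^0_{t-s}(|\C|\ge m)\le Ce^{-cms^2}$. Hence $\E^0|\C_N|^j\le C_jN^{2j}$. Together with \eqref{eq:GNZ} and \eqref{eq:T}, this shows that the degree of the origin in $H_N$ has $j$th moment at most $C_jN^{3j}$.

By Sidorenko's theorem \cite{Sid}, a tree with $m$ edges has at most $\sum_x\deg(x)^m$ homomorphisms into any finite graph. Apply this to $H_N$ in a large box. We find that the $H_N$-ball of radius $5$ around the origin has $2j$th moment at most $N^C$. Now (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Statement of the bounds}

\begin{definition}
An \emph{$N$-ring} is a cyclic sequence of at least three distinct points of $\eta$ such that consecutive points differ by an element of $T_N$ and all but at most two consecutive pairs are adjacent. The non-adjacent pairs are its \emph{jumps}, and its \emph{size} is its number of points. Let $q(n)$ be the intensity of the points that lie on an $n^\Gamma$-ring of size $n$.

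An \emph{$m$-loop} is a path of length $m\ge2$ whose endpoints differ by an element of $T_m$. A path of length $m$ is \emph{crumpled} if its endpoints are at distance at most $m^{1/64}$.
\end{definition}

The $m$-loops are $q(m+1)$-rare. If a path of length $m$ from $x$ to $y$ is not a loop, then $k(x-y)<m^{-3}$. Define
\[ F(x):=(1+|x|^2)^{-2a}. \]
Let $\nu_n(A)$ be the intensity of the pairs $(x,y)$ with $y-x\in A$ that are joined by a path of length in $[n/2,n]$, and set $\Phi(n):=n^{-1}\int F\dd\nu_n$.

\begin{prop}[Rings and crumpled paths are rare]\label{prop:rings}
For $n\ge n_0$, we have $q(n)\le n^{-a}$ and $\Phi(n)\le n^{-a/4}$, and the crumpled paths of length $n$ are $n^{-a/8}$-rare.
\end{prop}

The proof is by induction. To start it, let $\xi_i$ be independent and uniform in $B$. By \eqref{eq:GNZ} and \eqref{eq:T}, for each fixed $n\ge3$,
\begin{equation}\label{eq:base}
q(n)\le2^nn^{3\Gamma n}\,\p(|\xi_1+\dots+\xi_{n-1}|\le1)\longrightarrow0\qquad(d\to\infty).
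\end{equation}
So the bound on $q(n)$ holds for $n\le n_1$.

\subsection{Paths spread out if rings are rare}

\begin{lemma}\label{lem:spread}
Suppose that $q(m)\le m^{-a}$ for $n_0\le m\le N+1$. Then, for $n_0\le n\le N$, we have $\Phi(n)\le n^{-a/4}$, and the crumpled paths of length $n$ are $n^{-a/8}$-rare.
\end{lemma}

\begin{proof}
The second claim follows from the first, since $F(x)\ge4^{-a}n^{-a/16}$ when $|x|\le n^{1/64}$.

Let first $n\le200n_0$. The pairs with $|x-y|^2\ge n/4$ contribute at most $60(n/4)^{-2a}$ to $\Phi(n)$. By \eqref{eq:GNZ}, the contribution of the other pairs tends to zero as $d\to\infty$.

Now let $n>200n_0$. For each pair $(x,y)$ counted by $\nu_n$, fix a path $\gamma$ from $x$ to $y$ of length $L\in[n/2,n]$. By Lemma~\ref{lem:count}, the pairs for which $\gamma$ contains an $m$-loop with $m\ge n/200$ have intensity at most $n^{-a/3}$. We discard them. For every other pair, we cut $\gamma$ near each of the at least $n/7$ indices $i\in[L/3,2L/3]$. Let $\ell$ be the largest $m\ge n_0$ such that some $m$-loop in $\gamma$ has all its indices in $[i-3m,i+3m]$.

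\emph{Case 1: there is no such $m$.} Then
\[ k\big(\gamma[0,i],\gamma[i+1,L]\big)\le3\eps n_0^2+\sum_{m\ge n_0}m^{-2}\le\tfrac12, \]
so these two paths are decoupled. We mark their endpoints.

\emph{Case 2: $\ell$ exists.} Then $\ell<n/200$. Let $S:=\gamma[i-3\ell,i+3\ell]$, and let $i_-$ and $i_+$ be the first and last indices at which $\gamma$ lies in $S+T_\ell$. An interval of length $m\ge2\ell$ that meets $[i-3\ell,i+3\ell]$ lies in $[i-3m,i+3m]$, so it does not carry a loop. Consequently $3\ell<|i_\pm-i|<5\ell$.

We claim that $\gamma[0,i_-]$, $S$ and $\gamma[i_+,L]$ are decoupled, with $E=\{\gamma_{i_-},\gamma_{i_+}\}$. Pairs of points with index gap at least $2\ell$ contribute at most $3\sum_{m\ge2\ell}m^{-2}$. There are at most $8\ell^2$ other pairs, and each contributes at most $\ell^{-3}$. This proves the claim. We mark the endpoints of the two outer paths. In $S$, we mark $\gamma_i$ and two points $v_\pm\in\gamma_{i_\pm}+T_\ell$.

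In both cases, the outer paths have lengths in $[n/8,3n/4]$, and different indices $i$ give different tuples of marks. Let $\nu:=\nu_{3n/4}+\nu_{3n/8}+\nu_{3n/16}$. Theorem~\ref{thm:BK} gives
\[ \frac n7\big(n\Phi(n)-n^{-a/3}\big)\le\int F\dd(\nu\star\omega\star\nu), \]
where $\omega$ describes the displacement between the outer paths. It is rotation invariant and, by Lemma~\ref{lem:count}, its mass is at most
\[ 2+\sum_{n_0\le\ell\le N}4|T_\ell|^2\ell^Cq(\ell+1)^{1/2}\le3. \]

Let $|X|\le|Y|$. If $|Y|\ge1$, then $1+|X|^2+|Y|^2\ge\frac32(1+|X|^2)$. Otherwise, $F(X)F(Y)\ge16^{-a}$. In either case,
\[ (1+|X|^2+|Y|^2)^{-2a}\le(4/9)^a\big(F(X)+F(Y)\big)+16^aF(X)F(Y). \]
We combine this with \eqref{eq:rot} and the fact that $\nu$ has mass at most $Cn$. With $\bar\Phi$ the maximum of $\Phi$ at $3n/4$, $3n/8$ and $3n/16$, we obtain
\[ \Phi(n)\le C(4/9)^a\bar\Phi+C16^a\bar\Phi^2+n^{-a/3}. \]
By induction, $\bar\Phi\le(16/3)^{a/4}n^{-a/4}$. Since $(4/9)(16/3)^{1/4}<1$, each of the three terms is at most $n^{-a/4}/3$ when $a$ and then $n_0$ are large.
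\end{proof}

\subsection{Rings are rare if paths spread out}

Fix $N>n_1$ and put $\lambda:=\lceil N^{1/\Gamma}\rceil$. In this subsection, two points are \emph{near} if they differ by an element of $T_N$. Adjacent points are near.

\begin{lemma}[Many patterns]\label{lem:many}
Consider a $p$-rare class of \emph{patterns}, each of which is a path or an $N$-ring with at most $N$ points. Consider $K$ disjoint patterns $P_1,\dots,P_K$ with $\sum_{i<j}k(P_i,P_j)\le1/4$ that all meet one path of length at most $N$. The unions $P_1\cup\dots\cup P_K$ of this kind are $N^Cp^{K/2}$-rare.
\end{lemma}

\begin{proof}
Let $\gamma$ be the path. We build a set $W$, starting from $W=P_1$, and let $W'$ be the union of the patterns not yet added. If a point of $W$ is near a point of $W'$, we add the pattern that contains the latter point. Otherwise, we add a shortest subpath of $\gamma$ from $W+T_N$ to $W'+T_N$, which we call a \emph{connector}. By minimality, the connector is disjoint from $W\cup W'$, and none of its interior points is near $W\cup W'$. The next step then adds a pattern.

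We end with at most $2K$ disjoint pieces, linked in a tree by pairs of near points. They are decoupled, with $E$ the set of endpoints of the connectors, because
\[ 4K\eps+\tfrac14+(2K(N+1))^2N^{-3}\le\tfrac12. \]
Mark the points used by the links, and one point of $P_1$. By Lemma~\ref{lem:count}, the marks of a pattern have intensity at most $N^Cp^{1/2}$, and those of a connector at most $N^C$. The number of possible trees is bounded in terms of $K$, so Theorem~\ref{thm:BK} gives the claim.
\end{proof}

An \emph{arc} of a ring is a path formed by $3\lambda$ consecutive points of the ring. It is \emph{free} if it has no crumpled subpath of length at least $\lambda$, and no point in its middle third is near a point of the ring outside the arc.

\begin{lemma}[Free arcs]\label{lem:free}
The $N^\Gamma$-rings with size in $(10\lambda,N]$ that have a free arc are $N^{-4a}$-rare.
\end{lemma}

\begin{proof}
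Let $S$ be the ring without the arc, and let $T:=T_{N^\Gamma}$. Let $x$ be the last point in the first third of the arc that is near $S$, or the first point of the arc if there is none. Define $x'$ symmetrically in the last third. Then $x-v\in T$ and $x'-v'\in T$ for some $v,v'\in S$.

The subpath $P$ from $x$ to $x'$ has length at least $\lambda$, so $|x-x'|>\lambda^{1/64}$. No interior point of $P$ is near $S$. Hence $P$ and $S$ are decoupled, with $E=\{x,x'\}$. The set $S$ consists of at most three paths linked by jumps. By Lemma~\ref{lem:count}, the marks $(x,x')$ and $(v,v')$ each have intensity at most $N^C$.

In the product measure of Theorem~\ref{thm:BK}, the direction of $x'-x$ is uniform. Given $x$ and $v'$, the point $x'$ must lie in the ball $v'+T$, of radius $s\le2+\Gamma\log N$. A ball of radius $s$ covers at most a fraction $(2s/R)^{d-1}$ of a sphere of radius $R>2s$. So the intensity of the marks is at most
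\[ N^C\big(2s\lambda^{-1/64}\big)^{d-1}\le N^C\lambda^{-(d-1)/128}, \]
which is at most $N^{-4a}$ for large $d$.
\end{proof}

The next lemma is deterministic. A \emph{small pattern} is a crumpled path with length in $[\lambda,3\lambda]$, or an $N$-ring with size in $[\lambda,10\lambda]$. Put $r:=50\lambda\log N$.

\begin{lemma}[Small patterns]\label{lem:halving}
Let $\mathcal R$ be an $N^\Gamma$-ring of size $N$. Suppose that no $N^\Gamma$-ring of size greater than $10\lambda$ formed from its points has a free arc. Then, for each $x\in\mathcal R$, the ball $x+rB$ contains a jump of $\mathcal R$, or a small pattern formed from points of $\mathcal R$.
\end{lemma}

\begin{proof}
We repeatedly shrink a ring with a distinguished point, starting from $(\mathcal R,x)$. Suppose that the current ring has size $n>10\lambda$. As it has at most two jumps, there is an arc among the $9\lambda$ consecutive points that start at the distinguished point. By \eqref{eq:T}, this arc is within distance $10\lambda$ of that point. If the arc has a crumpled subpath of length at least $\lambda$, we stop.

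Otherwise, since the arc is not free, a point $y$ in its middle third is near a point $v$ of the ring outside the arc. The chord $\{y,v\}$ splits the ring into two cyclic sequences. Both contain $y$ and $v$, both have size greater than $\lambda$, and their sizes add up to $n+2$.

If each sequence inherits at most one old jump, then both are rings, and we keep the smaller one. Otherwise, we keep the one that inherits no old jump. It has at most one jump, so the first alternative applies at the next step. In both cases, $y$ becomes the distinguished point.

The quantity $n-2$ is at least halved in every two steps. After at most $2\log_2N+2$ steps, we have found a crumpled small pattern or a ring with size in $[\lambda,10\lambda]$, and it lies in $x+rB$. Such a ring is an $N$-ring unless it contains a jump of $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rings}]
By \eqref{eq:base} and Lemma~\ref{lem:spread}, it suffices to show that $q(N)\le N^{-a}$ for $N>n_1$, assuming that $q(n)\le n^{-a}$ for $n_0\le n<N$. Let $m:=\lfloor N^{1/5}\rfloor$. An $N$-ring of size $n\ge\lambda$ is an $n^\Gamma$-ring. By the induction hypothesis and Lemma~\ref{lem:spread}, the small patterns together with the crumpled paths of length $m$ form a $\lambda^{-a/9}$-rare class.

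Call $x\in\eta$ \emph{crowded} if $k(\{x\},\eta)>\sqrt N$. By \eqref{eq:GNZ},
\[ \E^0\exp\big(k(\{0\},\eta)\big)\le\exp\Big(k(0)+2\int(e^k-1)\Big)\le C, \]
so crowded points have intensity at most $Ce^{-\sqrt N}$.

Let $\mathcal R$ be an $N^\Gamma$-ring of size $N$ that contains no crowded point and no ring as in Lemma~\ref{lem:free}. We show that it contains $K$ patterns as in Lemma~\ref{lem:many}. Note that $\mathcal R$ is the union of at most two paths.

Suppose first that $\mathcal R$ has Euclidean diameter greater than $m^{1/64}$. Since $\Gamma>320$, this exceeds $5r(2K+2)$. Consecutive points are at distance at most $r$, so $\mathcal R$ has $2K+2$ points at mutual distance at least $4r$. Lemma~\ref{lem:halving} gives $2K$ small patterns at mutual distance at least $2r$. By \eqref{eq:T}, their total interaction is at most $N^2N^{-3}$. At least $K$ of them meet the same one of the two paths.

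Suppose next that the diameter is at most $m^{1/64}$. One of the two paths contains at least $N/(4m)$ disjoint subpaths of length $m$, and all of them are crumpled. As no point is crowded, each subpath $P$ has $k(P,P')>1/(4K^2)$ for at most $4K^2(m+1)\sqrt N$ of the others. This number is of order $N^{7/10}$, whereas $N/(4m)$ is of order $N^{4/5}$. We can therefore choose $K$ suitable subpaths greedily.

Thus the $N^\Gamma$-rings of size $N$ are $p$-rare, with
\[ p=Ce^{-\sqrt N}+N^{-4a}+N^C\lambda^{-aK/18}\le N^{C-4a}. \]
Lemma~\ref{lem:count}, applied with $H_{N^\Gamma}$, gives $q(N)\le N^{C-2a}$. Since $C$ does not depend on $a$, this is at most $N^{-a}$ for large $a$.
\end{proof}

\section{Bootstrap analysis}\label{sec:bootstrap}

\subsection{The size-biased cluster}

In this subsection and the next, assume that $z\in[1/2,2]$ satisfies \eqref{eq:B} and that $\chi=\chi(z)<\infty$. Let $\mathbb Q$ be the size-biased law of $\C$, given by $\mathbb Q[g]:=\E^0[|\C|g(\C)]/\chi$.

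\begin{lemma}\label{lem:three}
Consider a $p$-rare class of paths of length $n\ge1$. The $\mathbb Q$-expected number of points joined to the origin by a path of this class is at most
\[ (n+n_0)^Cp^{1/2}+\sum_{\ell>n+n_0}\ell^Cq(\ell+1)^{1/2}, \]
where $C$ does not depend on $a$.
\end{lemma}

\begin{proof}
Multiplied by $\rho\chi$, this expectation is the intensity of the triples $(x,v,y)$ in a common cluster such that a path $\alpha$ of the class joins $x$ to $v$. Choose a path $\gamma$ from $\alpha$ to $y$ that meets $\alpha$ only at $\gamma_0$. Then $\alpha\cup\gamma$ is a tree. Let $\ell$ be the largest $m>n+n_0$ such that the tree $\alpha\cup\gamma[0,3m]$ contains an $m$-loop, or let $\ell=n+n_0$ if there is none. Here $\gamma[0,j]$ means all of $\gamma$ when $j$ exceeds its length.

The set $S:=\alpha\cup\gamma[0,3\ell]$ is connected and has at most $5\ell$ points. By Lemma~\ref{lem:count}, triples of marks in such sets have intensity at most $\ell^Cp^{1/2}$ if $\ell=n+n_0$, and at most $\ell^Cq(\ell+1)^{1/2}$ otherwise. This handles the case $y\in S$, since $\rho\chi\ge c$.

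If $y\notin S$, let $\gamma_j$ be the last point of $\gamma$ in $S+T_\ell$, so that $j>3\ell$. Take $i>j$ and $x'\in S$. Then $k(\gamma_i-x')<\ell^{-3}$. The path from $x'$ to $\gamma_i$ in the tree has length $m\ge i-3\ell$. If $i\ge5\ell$, then $m\ge2\ell$ and $i\le3m$, so this path is not a loop and $k(\gamma_i-x')<(i-3\ell)^{-3}$. Summing over $i$ and $x'$ gives at most $15/\ell$.

Hence $S$ and the part of $\gamma$ from $\gamma_j$ to $y$ are decoupled, with $E=\{\gamma_j\}$. In $S$, mark $x$, $v$ and a point of $\gamma_j+T_\ell$. The pairs $(\gamma_j,y)$ have intensity at most $\rho\chi$. Theorem~\ref{thm:BK} completes the proof.
\end{proof}

From now on, the constants $c,C$ may depend on $a$ and $n_0$, which are fixed. Call a cluster \emph{good} if it has no point $v$ with $0<|v|\le1/2$. We claim that, uniformly in $z$ and $\sigma$,
\begin{equation}\label{eq:Q}
\mathbb Q\Big[\sum_{v\in\C}F(v)\Big]\le C,\qquad\mathbb Q(\C\text{ is good})\longrightarrow1\quad(d\to\infty).
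\end{equation}
For the first bound, sum Lemma~\ref{lem:three} over the graph distance $n$ from $0$ to $v$. If a geodesic to $v$ is not crumpled, then $F(v)\le n^{-a/16}$, and we take $p=2$. If it is crumpled, we use $F\le1$ and Proposition~\ref{prop:rings}. The sums converge because $a$ is large.

For the second statement, consider the paths of length $n$ whose endpoints are at distance at most $1/2$. They are crumpled, and for fixed $n$ their intensity tends to zero as $d\to\infty$. Now use Lemma~\ref{lem:three}, \eqref{eq:base} and dominated convergence.

\subsection{A lower bound on the derivative}

\begin{lemma}\label{lem:derivative}
We have $\I(|\C|)\ge\frac45z\chi^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:GNZ}, $\I(|\C|)$ is $z$ times the integral over $y$ of the expected increase of $|\C|$ when $y$ is added, provided that $y$ respects the hard core. We keep only the following situations. The cluster $\C$ equals a finite set $S_1$, and $y$ is adjacent to a single point $x\in S_1$, with $|x-y|\ge\sigma$. The cluster of $y$ outside $S_1$ equals a finite set $S_2$, and $(x,y)$ is the only adjacent pair between $S_1$ and $S_2$. The increase is then $|S_2|$.

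As in \eqref{eq:density}, such a pair $(S_1,S_2)$ has density
\[ z^{|S_1|+|S_2|-2}\exp\big(V(B_\sigma)-V((S_1\cup S_2)+B)\big). \]
By \eqref{eq:V2}, this is at least $e^{-V(B_\sigma)}w(S_1)\,w(S_2-y)\,(1-I)_+$, where
\[ I:=\sum_{\substack{v\in S_1,\,v'\in S_2\\(v,v')\ne(x,y)}}\one_B(v-v')+\sum_{v\in S_1,\,v'\in S_2}(\one_B\star\pi\star\one_B)(v-v'). \]
The factor $(1-I)_+$ vanishes if there is a second adjacent pair, so that condition can now be dropped. By mass transport, summing over $x\in S_1$ and moving $x$ to the origin biases $S_1$ by its size. Therefore
\begin{equation}\label{eq:I}
\I(|\C|)\ge\rho\chi^2\,\E\big[\one\{|\xi|\ge\sigma\}(1-I)_+\big].
\end{equation}
Here $x=0$, the point $y=\xi$ is uniform in $B$, and $S_1$ and $S_2-\xi$ have law $\mathbb Q$. All three are independent.

We may rotate $S_1$ and $S_2-\xi$ independently. Suppose that both are good. Fix $v\in S_1$ and $v''\in S_2-\xi$, and put $s:=|v|^2+|v''|^2$. After averaging over $\xi$ and the rotations, each of the two corresponding terms of $I$ is at most three times the probability that a sum of at most five independent isotropic vectors lies in $B$. These vectors include the rotated $v$ and $v''$, and also $\xi$. In the first sum of $I$ we have $s\ge1/4$. In the second sum there is a further uniform point of $B$.

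Let $\delta>0$. We claim that, for large $d$, this probability is at most
\[ \delta(1+s)^{-4a}\le\delta F(v)F(v''). \]
For $s\ge s_0(\delta)$, this follows from \eqref{eq:rot} with $\kappa=0$ and $\beta=4a+1$. For $s<s_0$, the squared norms of the vectors add up to at least $6/5$ with probability tending to one. By the variance bound before \eqref{eq:rot}, the probability then tends to zero uniformly as $d\to\infty$.

By \eqref{eq:Q}, the expectation of $I$ on the event that both clusters are good is at most $C\delta$. Hence the expectation in \eqref{eq:I} is at least $1-\eps-C\delta-o(1)$ as $d\to\infty$. Since $\rho\ge ze^{-3\eps}$, the lemma follows.
\end{proof}

\subsection{Closing the bootstrap}

Let $z_T:=\sup\{z\le2:\chi(z)<\infty\}$. We know that $z_T\ge1$.

\begin{prop}\label{prop:bootstrap}
We have $z_T\le11/6$ and $\chi(z_Te^{-s})\le3/s$ for $0<s\le1$.
\end{prop}

\begin{proof}
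Since $\chi(1/2)\le2$, hypothesis \eqref{eq:B} holds at $z=1/2$. Let $z^*$ be the supremum of those $z\le z_T$ for which it holds throughout $[1/2,z]$. Apply Lemma~\ref{lem:russo} to $|\C|\wedge n$, integrate in $t$, and let $n\to\infty$. By Fatou's lemma and Lemma~\ref{lem:derivative},
\[ \chi(z_2)-\chi(z_1)\ge\frac34\int_{z_1}^{z_2}\chi(z)^2\dd z\qquad(1/2\le z_1<z_2<z^*). \]
As $\chi$ is monotone, this gives $1/\chi(z)\ge\frac34(z^*-z)$ for $1/2\le z<z^*$. Since $\chi\ge1$, we get $z^*\le11/6$.

If $z=z^*e^{-s}\ge1/2$, then $z^*-z\ge s/2$, while $\chi(z)\le2$ for $z\le1/2$. So $\chi(z^*e^{-s})\le3/s$ for $0<s\le1$.

Suppose that $z^*<z_T$. Then $\chi(z^*e^\delta)\le1/\delta$ for all small $\delta>0$. For $s\le4\delta$, this gives $\chi(z^*e^{\delta-s})\le4/s$. For $4\delta<s\le1$, we have $\chi(z^*e^{\delta-s})\le3/(s-\delta)\le4/s$. Thus \eqref{eq:B} holds beyond $z^*$, a contradiction.
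\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
Let $t_T:=\log z_T$. By \eqref{eq:Mder} and Proposition~\ref{prop:bootstrap}, for $0<h\le1$,
\begin{equation}\label{eq:Mup}
M(t,h)\le e^6M(t_T-\sqrt h,h)\le e^6h\,\chi(z_Te^{-\sqrt h})\le C\sqrt h\qquad\big(t\le(t_T+\sqrt h)\wedge\log2\big).
\end{equation}
Since $\theta\le M$, it follows that $\theta(z_T)=0$, and that $\theta(z)\le C(z-z_T)$ for $z_T<z\le2$.

Next, fix $t\in(t_T,\log2]$, so that $\chi=\infty$ and $h/M(h)\to0$ as $h\to0$. By \eqref{eq:Mder} and \eqref{eq:AB}, for $h\le1$,
\[ \frac{2h}{M(2h)}-\frac h{M(h)}=\frac{h\,(2M(h)-M(2h))}{M(h)M(2h)}\le C\sqrt h. \]
Summing over dyadic scales, and using continuity in $t$, we obtain
\begin{equation}\label{eq:Mlow}
M(t,h)\ge c\sqrt h\qquad(t_T\le t\le\log2,\ 0<h\le1).
\end{equation}

By concavity in $h$, the ratio $R:=M(2h)/M(h)$ lies in $[1,2]$. So \eqref{eq:AB} gives
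\[ 1-\log_2R\le2-R\le M+C\,\partial_tM. \]
Average this over $h=2^{-1},\dots,2^{-j}$. The logarithms telescope, and by \eqref{eq:Mlow} the left-hand side is at least $1/2-C/j$ for $t\ge t_T$. Integrate from $t_T$ to $t$ and let $j\to\infty$. As $M(t,h)\downarrow\theta(e^t)$ when $h\downarrow0$, we find that $t-t_T\le C\theta(e^t)$. Hence $z_c=z_T$, and \eqref{eq:beta} holds.

The upper bound in \eqref{eq:gamma} follows from Proposition~\ref{prop:bootstrap} and monotonicity. For the lower bound, let $0<s\le1$. By \eqref{eq:Mder} and \eqref{eq:Mlow},
\[ s^2\chi(z_ce^{-s})\ge M(t_T-s,s^2)\ge e^{-3}M(t_T,s^2)\ge cs. \]
For $z<z_c/e$, it suffices that $\chi\ge1$.

Finally, let $z=z_c$. The upper bound in \eqref{eq:delta} follows from \eqref{eq:Mup} with $h=1/n$, and it implies $\E^0[|\C|\wedge n]\le C\sqrt n$. By \eqref{eq:Mlow},
\[ c\sqrt h\le M\le Ch\sqrt n+\p^0(|\C|\ge n). \]
Taking $h$ to be a small multiple of $1/n$ gives the lower bound.
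\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
We have shown that $z_c=z_T\in[1,11/6]$, and that \eqref{eq:B} holds at $z_c$. Write $\tau=\tau_{z_c}$. By Lemma~\ref{lem:count}(a) and Proposition~\ref{prop:rings},
\[ \int F\tau\le\rho^{-1}\Big(60n_0+\sum_{j\ge1}2^jn_0\,\Phi(2^jn_0)\Big)\le C. \]
Removing the last point of a path and using \eqref{eq:GNZ} gives $\tau\le2\cdot\one_B+2\cdot\one_B\star\tau$. So it suffices to bound $(\one_B\star\tau^{\star j})(0)$ for $j=2,3$. We have $\one_B(x)\le2^{6a}(1+|x|^2)^{-6a}$, and $\tau$ is rotation invariant. Hence \eqref{eq:rot} yields
\[ (\one_B\star\tau^{\star j})(0)\le C\int\Big(1+\sum_{i\le j}|x_i|^2\Big)^{-6a}\prod_{i\le j}\tau(x_i)\dd x_i\le C\Big(\int F\tau\Big)^j\le C.\qedhere \]
\end{proof}

\end{document}
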